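\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[theo]{Remark}

\newcommand{\Out}{\mathrm{Out}(F_N)}
\newcommand{\CVb}{\overline{CV_N}}
\newcommand{\PC}{\mathbb{P}Curr_N}
\newcommand{\FF}{\mathcal{FF}_N}
\newcommand{\FI}{\mathcal{FI}}
\newcommand{\tFI}{\widetilde{\mathcal{FI}}}
\newcommand{\Dual}{\mathrm{Dual}}
\newcommand{\card}{\mathrm{card}\,}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{The Poisson boundary of $\Out$ beyond finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be any nonelementary probability measure on $\Out$. We show that the random walk on $(\Out,\mu)$ almost surely converges in compactified outer space to a single tree, which is uniquely ergometric and uniquely ergodic. We then prove that $\partial CV_N$, with the hitting measure, is the Poisson boundary if $\mu$ has finite entropy, or if its tail satisfies an explicit series test. The test involves no entropy and is weaker than a finite logarithmic moment. It is sharp: every tail bound that fails it is satisfied by a measure whose Poisson boundary is strictly larger. For instance, the bound $\mu\{|g|>r\}=o(\log\log\log r/\log r)$ is sufficient, and the same bound with $O$ in place of $o$ is not. The identification extends to actions on hyperbolic spaces with a WPD element.
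\end{abstract}

\section*{Introduction}

Much of what is known about $\Out$ comes from its actions on Culler and Vogtmann's outer space $CV_N$ and on the complex $\FF$ of free factors. These spaces play the parts that Teichm\"uller space and the curve complex play for a mapping class group. We study the limiting behaviour of random walks on them when the steps may be very large. Throughout, $N\ge3$.

A probability measure $\mu$ on a countable group $G$ defines a random walk $g_n=s_1\cdots s_n$, whose increments $s_i$ are independent with law $\mu$. Following Horbez \cite{Hor}, we call a measure on $\Out$ \emph{nonelementary} if the group generated by its support has no finite orbit of conjugacy classes of proper free factors, of projective arational trees, or of nontrivial conjugacy classes of $F_N$.

For mapping class groups, Kaimanovich and Masur \cite{KM} proved that nonelementary random walks converge to uniquely ergodic foliations. For $\Out$, Horbez proved convergence to a \emph{simplex} of free arational trees. He asked whether this simplex is almost surely a point (the limit is \emph{uniquely ergometric}), and whether it is dual to a single projective current (the limit is \emph{uniquely ergodic}) \cite[Question 2.2]{Hor}. Namazi, Pettet and Reynolds \cite{NPR} gave a positive answer for measures with finite first moment. Our first theorem removes this assumption.

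\begin{theo}\label{A}
Let $\mu$ be a nonelementary probability measure on $\Out$. Almost surely, there is a free arational tree $T_\infty\in\partial CV_N$ such that $g_nT_0\to T_\infty$ for all $T_0\in CV_N$, and $T_\infty$ is uniquely ergometric and uniquely ergodic. Its law $\nu$ is the only $\mu$-stationary probability measure on $\partial CV_N$.
\end{theo}

The space $(\partial CV_N,\nu)$ is the \emph{Poisson boundary} of $(\Out,\mu)$ when $T_\infty$ determines every shift-invariant event of the sample path, or equivalently when it accounts for all bounded harmonic functions. The main theorem of \cite{Hor} identifies the Poisson boundary with the space of limit simplices when $\mu$ has both finite entropy and a finite logarithmic moment for the word metric. Chawla, Forghani, Frisch and Tiozzo \cite{CFFT} removed the moment condition. Their theorem covers generating measures of finite entropy on any group with a nonelementary action on a hyperbolic space containing a WPD element.

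Much less is known in infinite entropy. Forghani and Tiozzo \cite{FT} showed that a logarithmic moment suffices on free semigroups, where there is no cancellation. On the other hand, Chawla and Frisch \cite{CF} showed that some assumption is needed, even on $F_2$. Their theorem does not say how heavy the tail of a counterexample has to be. We determine this exactly.

A \emph{length function} on $G$ is a map $|\cdot|:G\to[0,\infty)$ with $|gh|\le|g|+|h|$. On $\Out$ we have in mind the word length and the \emph{free factor length} $d_{\FF}(o,go)$, where $o$ is a base vertex. Say that a nonincreasing function $\theta:[0,\infty)\to[0,1]$ satisfies (T) if
\begin{equation}\tag{T}
\sum_{n\ge1}\frac1n\bigl(1-\theta(e^{\eps n})\bigr)^n=\infty\qquad\text{for every }\eps>0.
\end{equation}
A measure $\mu$ satisfies (T) for a given length function if its tail $\theta(r)=\mu\{g:|g|>r\}$ does. The free factor length is at most a multiple of the word length, so (T) for the word length implies (T) for the free factor length. Our main results are the following.

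\begin{theo}\label{B}
Let $\mu$ be a nonelementary probability measure on $\Out$. Assume that $\mu$ satisfies \textup{(T)} for the free factor length, or that $\mu$ has finite entropy. Then $(\partial CV_N,\nu)$ is the Poisson boundary of $(\Out,\mu)$.
\end{theo}

\begin{theo}\label{C}
Let $|\cdot|$ be a length function on $\Out$, and let $\theta:[0,\infty)\to[0,1]$ be a nonincreasing function that fails \textup{(T)}. There is a probability measure $\mu$ whose support generates the group $\Out$, with $\mu\{g:|g|>r\}\le\theta(r)$ for all large $r$, such that $(\partial CV_N,\nu)$ is not the Poisson boundary of $(\Out,\mu)$.
\end{theo}

Thus a bound $\theta$ on the tail forces the identification \emph{if and only if} $\theta$ satisfies (T). Here are some cases.
\begin{itemize}
\item Condition (T) holds if $\liminf_{r\to\infty}\theta(r)\log r<\infty$, because the sums over the blocks $m\le n\le 2m$ then do not tend to $0$. In particular a finite logarithmic moment is enough, and the entropy assumption of \cite{Hor} can simply be deleted. An example of infinite entropy is obtained by spreading a mass proportional to $n^{-2}$ uniformly over the word sphere of radius $n$, for each $n\ge 1$.
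\item It holds if $\theta(r)=o(\log\log\log r/\log r)$, because the terms are eventually at least $1/(n\log n)$.
\item It fails if $\theta(r)=c\log\log\log r/\log r$ for large $r$, for any $c>0$: take $\eps<c$.
\end{itemize}

We now outline the proofs. Kaimanovich's criterion for maximality of a boundary \cite{Kai} is stated in terms of the entropy of the walk conditioned on its limit. We use instead the information about $g_n$ that is contained in the Poisson boundary and not in the limit. Such quantities go back to \cite{KV,Der,Kai}. The point is that this one is an additive cocycle whose negative part is always integrable, so the ergodic theorem applies with no finiteness assumption. It then suffices to place $g_n$ in a small set along a sparse random sequence of times, and (T) provides these times. The strips that we use are a variant of those of Maher and Tiozzo \cite{MT18,MT21}. The finite entropy case of Theorem \ref{B} is due to \cite{CFFT} for generating measures; we include a short version of their argument so as to cover all nonelementary measures.

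As in \cite{CF}, the measures of Theorem \ref{C} come from stopping a finitely supported walk at a randomized time. The stopping rule and its analysis are different: each step reads its own length from its first letters, and a first moment estimate shows that two walks along the same infinite word can avoid each other forever. Theorem \ref{A} is proved by a contraction argument modelled on the theory of random matrix products \cite{GR}.

Theorem \ref{B} is deduced from a statement about $\FF$ which holds for general hyperbolic spaces (Theorem \ref{WPD}). It applies, for example, to generating measures on nonelementary hyperbolic groups and on mapping class groups. To our knowledge, the case of condition (T) is new already for free groups.

\section{Preliminaries on $\Out$ and its boundaries}

\subsection{Trees and currents}\label{sec-trees}

Fix a basis $x_1,\dots,x_N$ of $F_N$, with Cayley tree $R$. Let $\overline{cv_N}$ be the space of minimal very small $F_N$-trees, with the topology given by translation lengths. Its projectivization is the compact space $\CVb=CV_N\cup\partial CV_N$.

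A \emph{current} is a Radon measure on the space of pairs of distinct points of $\partial F_N$, invariant under $F_N$ and under the flip. A current $\eta$ is determined by its weights $\eta(v)$, indexed by the nontrivial reduced words, and convergence of currents means convergence of all weights. A cyclically reduced word $c$ defines a \emph{rational} current $\eta_c$, for which $\eta_c(v)$ counts the occurrences of $v^{\pm1}$ in the cyclic word $c$. Multiples of rational currents are dense, and the space $\PC$ of projective currents is compact \cite{Kap}.

Kapovich and Lustig \cite{KL09} constructed a continuous $\Out$-invariant pairing $\langle T,\eta\rangle\ge0$ between $\overline{cv_N}$ and currents. It is homogeneous in $T$ and linear in $\eta$, and $\langle T,\eta_c\rangle$ is the translation length of $c$ in $T$. It is positive when $T$ is free and simplicial and $\eta\ne0$. Set
\[
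\|\eta\|=\langle R,\eta\rangle,\qquad \lambda(T)=\max_{\|\eta\|=1}\langle T,\eta\rangle .
\]
We represent points of $\PC$ by currents with $\|\eta\|=1$, and points of $\CVb$ by trees with $\lambda(T)=1$. These representatives define a continuous function on $\CVb\times\CVb$:
\[
\rho(T,T')=\min_{\|\eta\|=1}\bigl(\langle T,\eta\rangle+\langle T',\eta\rangle\bigr).
\]

For $g\in\Out$, let $\lambda_g=\lambda(g^{-1}R)=\max_{\|\eta\|=1}\|g\eta\|\ge1$. By White's theorem \cite{FM}, this is the least Lipschitz constant of an equivariant map $R\to g^{-1}R$. Moving the image of the base vertex to a nearest vertex, we get a representative $\phi\in\mathrm{Aut}(F_N)$ of $g$ with $|\phi(x_i)|\le2\lambda_g$ for all $i$. In particular $\lambda_g\to\infty$ as $g$ leaves every finite set. By the bounded cancellation lemma \cite[Lemma 3.1]{BFH}, if $uu'$ is reduced, then at most $C_N\lambda_g$ letters of $\phi(u)$ cancel against $\phi(u')$. Here $C_N$ depends only on $N$.

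\subsection{Arational trees}

A tree in $\partial CV_N$ is \emph{arational} if each proper free factor acts freely and discretely on its minimal subtree. Let $\tFI$ be the set of free arational trees. Write $T\sim T'$ when two of them have the same dual lamination, and let $\FI=\tFI/{\sim}$. For $\xi\in\FI$, we denote by $\Delta(\xi)\subseteq\partial CV_N$ the corresponding class, or simplex. Let $\Dual(T)=\{\eta\in\PC:\langle T,\eta\rangle=0\}$.

\begin{theo}[{\cite{KL10,BR,Ham}; see \cite[Theorems 1.2 and 1.6]{Hor}}]\label{duality}
For $T\in\tFI$, the set $\Dual(T)$ is nonempty and depends only on the class of $T$. If $T'\in\CVb$ and $\Dual(T')$ meets $\Dual(T)$, then $T'\in\tFI$ and $T'\sim T$.
\end{theo}

So we may write $\Dual(\xi)$ for $\xi\in\FI$, and the class of $T\in\tFI$ is the zero set of $\rho(T,\cdot)$. The maps $\Delta$ and $\Dual$ are equivariant, and send distinct points of $\FI$ to disjoint compact sets. As maps on $\tFI$ they have closed graphs and compact targets. Hence they are upper semicontinuous: for $V$ open, the sets $\{\xi:\Delta(\xi)\subseteq V\}$ and $\{\xi:\Dual(\xi)\subseteq V\}$ are open in $\FI$. A tree in the class $\xi$ is \emph{uniquely ergometric} if $\Delta(\xi)$ is a point, and \emph{uniquely ergodic} if $\Dual(\xi)$ is a point.

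\subsection{The free factor complex and fully irreducible elements}

Let $G$ act by isometries on a hyperbolic space $(X,d)$ with base point $o$. A loxodromic element $\varphi\in G$ is \emph{WPD} if for every $r$ there is $m\ge1$ such that only finitely many $h\in G$ move both $o$ and $\varphi^mo$ by at most $r$.

\begin{theo}[\cite{BF,BR,Ham}]\label{factor}
The complex $\FF$ is hyperbolic. An element of $\Out$ acts loxodromically on it if and only if it is fully irreducible, and it is then WPD. The space $\FI$ embeds equivariantly in $\partial\FF$. If all limit points of a sequence $(h_nR)$, with $h_n\in\Out$, lie in $\Delta(\xi)$ for some $\xi\in\FI$, then $h_no\to\xi$.
\end{theo}

A homeomorphism of a compact space has \emph{north--south dynamics} if it has two fixed points such that its positive powers converge to the first, uniformly on compact sets that miss the second. An element of $\Out$ is \emph{atoroidal} if no positive power of it fixes a nontrivial conjugacy class.

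\begin{theo}[\cite{LL,Uya,Rey}]\label{NS}
A fully irreducible element has north--south dynamics on $\CVb$. If it is also atoroidal, then it has north--south dynamics on $\PC$, and its attracting tree lies in $\tFI$.
\end{theo}

\section{Convergence of random walks to a single tree}\label{sec-conv}

We use the following notation for any countable group. Let $(s_n)_{n\in\mathbb Z}$ be independent with law $\mu$, and define $g_n$ for $n\in\mathbb Z$ by $g_0=e$ and $g_n=g_{n-1}s_n$. The path $(g_{-n})_{n\ge0}$ is independent of $(g_n)_{n\ge0}$, and is the random walk with law $\check\mu(g)=\mu(g^{-1})$. The Bernoulli shift $U$ on increments is ergodic. Let $\Gamma_\mu$ be the semigroup generated by the support of $\mu$. If $\nu$ is $\mu$-stationary and $h\in\Gamma_\mu$, then $\nu$ dominates a positive multiple of $h\nu$.

In this section $\mu$ is a nonelementary measure on $\Out$. We start from Horbez's convergence theorem.

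\begin{theo}[{\cite[Theorem 2.1 and Proposition 2.4]{Hor}}]\label{horbez}
Almost surely there is $\xi_+\in\FI$ such that, for all $T_0\in CV_N$, all limit points of $(g_nT_0)_{n\ge0}$ lie in $\Delta(\xi_+)$. The law $\nu_+$ of $\xi_+$ is nonatomic, and is the only $\mu$-stationary probability measure on $\FI$. Every $\mu$-stationary probability measure on $\partial CV_N$ is concentrated on $\tFI$.
\end{theo}

Applied to $\check\mu$, this also gives a limit $\xi_-$ of $(g_{-n})$. It is independent of $\xi_+$, so $\xi_-\neq\xi_+$ almost surely. The rest of the section proves the following.

\begin{prop}\label{UE}
For $\nu_+$-almost every $\xi$, both $\Delta(\xi)$ and $\Dual(\xi)$ are single points.
\end{prop}

\begin{proof}[Proof of Theorem \ref{A}]
Convergence and unique ergodicity follow from Theorem \ref{horbez} and Proposition \ref{UE}. A stationary measure on $\partial CV_N$ lives on $\tFI$ and projects to $\nu_+$. Almost every fibre of the projection is a point, so this determines the measure.
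\end{proof}

\subsection{An atoroidal fully irreducible element in $\Gamma_\mu$}

\begin{lemma}\label{iwip}
The semigroup $\Gamma_\mu$ contains an atoroidal fully irreducible element.
\end{lemma}

\begin{proof}
Let $\gamma_n=g_ng_{-n}^{-1}=s_1\cdots s_n\,s_{-n+1}\cdots s_0\in\Gamma_\mu$. The pair $(\gamma_n,g_n)$ has the law of $(g_{2n},g_n)$, and $\rho(g_{2n}R,g_nR)\to0$ almost surely by Theorem \ref{horbez}. So $\rho(\gamma_nR,g_nR)\to0$ in probability. Likewise $\rho(\gamma_n^{-1}R,g_{-n}R)\to0$ in probability. Pass to a subsequence along which both limits hold almost surely, and fix a typical path. By Theorem \ref{duality}, the limit points of $\gamma_n^{\pm1}R$ lie in $\Delta(\xi_\pm)$, where $\xi_-\ne\xi_+$.

By Theorem \ref{factor}, $\gamma_n^{\pm1}o\to\xi_\pm$. So $d(o,\gamma_no)\to\infty$, while the Gromov product $(\gamma_no\,|\,\gamma_n^{-1}o)_o$ stays bounded. Hence $\gamma_n$ is loxodromic, and therefore fully irreducible, for large $n$.

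If $\gamma_n$ is not atoroidal, summing the rational currents in a finite orbit gives a current $\eta$ with $\gamma_n\eta=\eta$ and $\|\eta\|=1$. Then $\langle\gamma_n^{\pm1}R,\eta\rangle=1$, so
\[
\rho(\gamma_nR,\gamma_n^{-1}R)\le\lambda(\gamma_nR)^{-1}+\lambda(\gamma_n^{-1}R)^{-1}.
\]
The right side tends to $0$, whereas $\rho$ is positive on the compact set $\Delta(\xi_+)\times\Delta(\xi_-)$. So this happens for only finitely many $n$.
\end{proof}

\subsection{Equicontinuity of weights}

Pairings with trees do not separate currents, so we will need to control weights directly. The next lemma uses bounded cancellation in the manner of \cite{Kap,KL09}.

\begin{lemma}\label{equi}
For each nontrivial reduced word $v$, the functions $\eta\mapsto(g\eta)(v)/\lambda_g$, for $g\in\Out$, are equicontinuous on $\{\|\eta\|=1\}$.
\end{lemma}

\begin{proof}
Let $\phi$ represent $g$ as in Section \ref{sec-trees}. Let $n(w)$ be the number of occurrences of $v^{\pm1}$ in the reduced form of $\phi(w)$. Then $n(w)=n(w^{-1})\le2\lambda_g|w|$. By bounded cancellation, whenever $uu'$ is reduced,
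\[
|n(uu')-n(u)-n(u')|\le B:=(2C_N+|v|)\lambda_g .
\]
Let $c$ be cyclically reduced and let $m\ge1$. We have $(g\eta_c)(v)=\lim_kn(c^k)/k$. Cut $c^k$ into pieces of length $m$, apart from two shorter end pieces, and apply the above inequality at each of the at most $k|c|/m+1$ cuts. Average over the $m$ possible offsets, divide by $k$, and let $k\to\infty$. This gives, for $\eta=\eta_c$,
\[
\Bigl|(g\eta)(v)-\frac1{2m}\sum_{|w|=m}\eta(w)\,n(w)\Bigr|\le\frac Bm\|\eta\| .
\]
By homogeneity and density, the inequality holds for all currents. So if $\|\eta\|=\|\eta'\|=1$, then
\[
\frac{|(g\eta)(v)-(g\eta')(v)|}{\lambda_g}\le\sum_{|w|=m}|\eta(w)-\eta'(w)|+\frac{2(2C_N+|v|)}m .
\]
The right side does not depend on $g$, and $m$ is arbitrary.
\end{proof}

\subsection{Unique ergodicity of the limit}

Let $(K,D)$ be either $(\CVb,\Delta)$ or $(\PC,\Dual)$. Let $\Lambda$ be the set of $z\in K$ such that $\nu_+\{\xi:D(\xi)\subseteq V\}>0$ for every open neighbourhood $V$ of $z$.

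\begin{lemma}\label{contraction}
Let $z_1,z_2\in\Lambda$, and let $f:K\to\mathbb R$ be continuous. Assume that $f(gz)=a_g(z)/b_g(z)$ for all $g\in\Out$ and $z\in K$, where $(a_g)$ and $(b_g)$ are uniformly bounded equicontinuous families, $b_g>0$, and $\inf_g\bigl(b_g(z_1)+b_g(z_2)\bigr)>0$. Then $f$ is constant on $D(\xi)$ for $\nu_+$-almost every $\xi$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. The hypotheses give open neighbourhoods $V_i$ of $z_i$ such that, for every $g$, the oscillation of $f$ is less than $\delta$ on $gV_1$ or on $gV_2$. Let $E$ be the event that the oscillation of $f$ on $D(\xi_+)$ is less than $\delta$. The point $g_n^{-1}\xi_+$ has law $\nu_+$ and is independent of $s_1,\dots,s_n$. Therefore
\[
\PP(E\mid s_1,\dots,s_n)\ge\min_{i=1,2}\nu_+\{\xi:D(\xi)\subseteq V_i\}>0
\]
for all $n$. The left side converges almost surely to $\mathbf 1_E$, so $\PP(E)=1$.
\end{proof}

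\begin{proof}[Proof of Proposition \ref{UE}]
By stationarity, $\Lambda$ is invariant under $\Gamma_\mu$. Let $\varphi\in\Gamma_\mu$ be given by Lemma \ref{iwip}, and let $V$ be an open neighbourhood of its attracting point in $K$. Its repelling point belongs to at most one set $D(\xi)$, and $\nu_+$ is nonatomic. So for almost every $\xi$ we have $D(\varphi^j\xi)\subseteq V$ for all large $j$. Thus $\varphi^j\nu_+\{D\subseteq V\}>0$ for some $j$, and the attracting point lies in $\Lambda$.

Let $T_1\in\tFI$ and $\eta_1$ be the attracting tree and current of $\varphi$. Applying powers of $\varphi$ to a tree in $\Delta(\xi)$ and a current in $\Dual(\xi)$, for typical $\xi$, gives $\langle T_1,\eta_1\rangle=0$. Some $h$ in the support of $\mu$ moves the class of $T_1$, since otherwise this class would carry a stationary Dirac mass. Put $T_2=hT_1$ and $\eta_2=h\eta_1$, renormalized. Then $T_1,T_2$ and $\eta_1,\eta_2$ belong to the respective sets $\Lambda$. By Theorem \ref{duality},
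\begin{equation}\label{positive}
\rho(T_1,T_2)>0\qquad\text{and}\qquad\min_{\lambda(T)=1}\langle T,\eta_1+\eta_2\rangle>0 .
\end{equation}

\emph{Trees.} Let $\eta_0$ be the sum of the rational currents of the $x_i$ and of the $x_ix_j$ with $i<j$. By Serre's lemma it pairs positively with every tree in $\CVb$. The countably many continuous functions $f_c(T)=\langle T,\eta_c\rangle/\langle T,\eta_0\rangle$ separate the points of $\CVb$. We have $f_c(gT)=a_g(T)/b_g(T)$ with
\[
a_g(T)=\frac{\langle T,g^{-1}\eta_c\rangle}{\|g^{-1}\eta_0\|},\qquad b_g(T)=\frac{\langle T,g^{-1}\eta_0\rangle}{\|g^{-1}\eta_0\|}.
\]
Since $\|g^{-1}\eta_c\|/\|g^{-1}\eta_0\|=f_c(gR)$ is bounded, these are pairings with currents from a fixed compact set. So they are uniformly bounded and equicontinuous. Also $b_g(T_1)+b_g(T_2)\ge\rho(T_1,T_2)$. By Lemma \ref{contraction}, every $f_c$ is constant on $\Delta(\xi)$ for almost every $\xi$.

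\emph{Currents.} The countably many functions $f_v(\eta)=\eta(v)/\|\eta\|$ separate the points of $\PC$. We have $f_v(g\eta)=a_g(\eta)/b_g(\eta)$ with
\[
a_g(\eta)=\frac{(g\eta)(v)}{\lambda_g},\qquad b_g(\eta)=\frac{\langle g^{-1}R,\eta\rangle}{\lambda_g},
\]
and $0\le a_g\le b_g\le1$. The family $(a_g)$ is equicontinuous by Lemma \ref{equi}. Each $b_g$ is the pairing with a tree of the compact set $\{\lambda=1\}$. So $(b_g)$ is equicontinuous, and $b_g(\eta_1)+b_g(\eta_2)$ is bounded below by \eqref{positive}. Lemma \ref{contraction} applies again.
\end{proof}

\section{Identification of the Poisson boundary}

\subsection{Boundaries and statement of the general result}

Let $\mu$ be a probability measure on a countable group $G$. The Poisson boundary $(\Pi,\nu_\Pi)$ is the space of ergodic components of the time shift $(g_n)\mapsto(g_{n+1})$ on paths. A \emph{$\mu$-boundary} $(B,\nu)$ is an equivariant quotient of it; see \cite{Kai}. Let $\beta\in\Pi$ and $\xi\in B$ be the images of the sample path. Then $\xi$ is a function of $\beta$, and $\beta\circ U^n=g_n^{-1}\beta$, $\xi\circ U^n=g_n^{-1}\xi$. The space $(B,\nu)$ is the Poisson boundary exactly when $\beta$ is almost surely a function of $\xi$. Limit points of convergent random walks give $\mu$-boundaries.

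\begin{theo}\label{WPD}
Let $G$ act by isometries on a separable geodesic hyperbolic space $X$, and let $|g|=d(o,go)$. Assume that
\begin{enumerate}
\item[(a)] $g_no$ and $g_{-n}o$ almost surely converge to points $\xi_+$ and $\xi_-$ of $\partial X$, whose laws $\nu_+$ and $\nu_-$ are nonatomic, and
\item[(b)] $\Gamma_\mu$ contains a WPD element.
\end{enumerate}
If $\mu$ satisfies \textup{(T)}, or has finite entropy, then $(\partial X,\nu_+)$ is the Poisson boundary of $(G,\mu)$.
\end{theo}

By \cite[Theorem 1.1]{MT18}, assumption (a) holds whenever the action is nonelementary and $\Gamma_\mu=G$.

\begin{proof}[Proof of Theorem \ref{B}]
Take $X=\FF$. Assumption (a) follows from Theorems \ref{horbez} and \ref{factor}, and (b) from Lemma \ref{iwip} and Theorem \ref{factor}. So $\xi_+$ determines the point of the Poisson boundary. It is the class of $T_\infty$, so $T_\infty$ determines that point too.
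\end{proof}

\subsection{A criterion with no finiteness assumption}

For a $\mu$-boundary $(B,\nu)$, let $p_n^\xi(g)=\PP(g_n=g\mid\xi)$.

\begin{prop}\label{criterion}
Assume that for every $\eps>0$, with positive probability,
\[
\liminf_{n\to\infty}-\frac1n\log p_n^\xi(g_n)\le\eps .
\]
Then $(B,\nu)$ is the Poisson boundary.
\end{prop}

\begin{proof}
For $g\in\Gamma_\mu$ we have $g\nu\ll\nu$. Given $s_1,\dots,s_n$, the law of $\xi$ is $g_n\nu$. So for $h_1,\dots,h_n$ in the support of $\mu$, Bayes' formula gives
\begin{equation}\label{bayes}
\PP(s_1=h_1,\dots,s_n=h_n\mid\xi)=\mu(h_1)\cdots\mu(h_n)\,\frac{d(h_1\cdots h_n\nu)}{d\nu}(\xi).
\end{equation}
The same holds for $\beta$ and $\nu_\Pi$. Define the almost surely finite random variables
\[
I_n=\log\frac{dg_n\nu_\Pi}{d\nu_\Pi}(\beta)-\log\frac{dg_n\nu}{d\nu}(\xi)=\log\frac{p_n^\beta(g_n)}{p_n^\xi(g_n)} .
\]
The chain rule for Radon--Nikodym derivatives gives $I_n=\sum_{i<n}I_1\circ U^i$. Conditioning on $\beta$, which determines $\xi$, we find
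\[
\EE\, e^{-I_1}=\EE\sum_{g:\;p_1^\beta(g)>0}p_1^\xi(g)\le1 .
\]
So the negative part of $I_1$ is integrable. By Birkhoff's theorem, $I_n/n$ converges almost surely to $\EE I_1\in(-\infty,+\infty]$. Since $I_n\le-\log p_n^\xi(g_n)$, the hypothesis gives $\EE I_1\le0$. Then the nonnegative variable $e^{-I_1}-1+I_1$ has mean at most $0$. Hence $I_1=0$ almost surely, and so $I_n=0$ for all $n$.

By \eqref{bayes}, the conditional laws of $(s_1,\dots,s_n)$ given $\beta$ and given $\xi$ agree at every atom of the former. Both are probability measures, so they are equal. As $n$ is arbitrary, $\PP(E\mid\beta)=\PP(E\mid\xi)$ for every event $E$ of the forward path. For $E\in\sigma(\beta)$ this says that $\mathbf 1_E$ is a function of $\xi$.
\end{proof}

Now let $(B_+,\nu_+)$ be a $\mu$-boundary and $(B_-,\nu_-)$ a $\check\mu$-boundary, and let $\xi_\pm$ be the images of the two halves of the bilateral path. Again $\xi_\pm\circ U^n=g_n^{-1}\xi_\pm$.

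\begin{cor}\label{counting}
Assume that for every $\eps>0$ there is a set of pairs $(\xi_-,\xi_+)$ of positive measure with the following property. There are sets $A_n\subseteq G$, depending on the pair, such that $\card A_n\le e^{\eps n}$ for large $n$ and, conditionally on the pair, almost surely $g_n\in A_n$ for infinitely many $n\geq 0$. Then $(B_+,\nu_+)$ is the Poisson boundary.
\end{cor}

\begin{proof}
As $\xi_-$ is independent of the forward path, the law of $g_n$ given the pair is $p_n^{\xi_+}$. So for large $n$, the conditional probability that $g_n\in A_n$ and $p_n^{\xi_+}(g_n)<e^{-2\eps n}$ is at most $e^{-\eps n}$. By the Borel--Cantelli lemma, the lower limit in Proposition \ref{criterion} is conditionally almost surely at most $2\eps$. This last event does not involve the $A_n$, so they need not be chosen measurably.
\end{proof}

\subsection{The tail condition and the strip criterion}

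Condition (T) says that the largest of the first $n$ steps is subexponential along a subsequence. The next lemma is a simple case of the classical series tests for partial maxima \cite{BN,Kla}.

\begin{lemma}\label{maxima}
Let $Y_1,Y_2,\dots$ be independent nonnegative variables with the same tail $\theta$, and let $M_n=\max_{i\le n}Y_i$.
\begin{enumerate}
\item If $\theta$ satisfies \textup{(T)}, then for every $\eps>0$, almost surely $M_n\le e^{\eps n}$ for infinitely many $n$.
\item If the series in \textup{(T)} converges for some $\eps$, then almost surely $M_n>e^{\eps n/4}$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi_\eps(n)=\PP(M_n\le e^{\eps n})$, so that the series in (T) is $\sum_n\pi_\eps(n)/n$. For $2^j\le n<2^{j+1}$ we have
\[
\pi_{\eps/2}(2^{j+1})\le\pi_\eps(n)\le\pi_{2\eps}(2^j).
\]
Let $E_j=\{M_{2^j}\le e^{\eps2^{j-1}}\}$, which has probability $\pi_{\eps/2}(2^j)$. In case 2 we get $\sum_j\PP(E_j)<\infty$, and the claim follows from the Borel--Cantelli lemma and monotonicity of $M_n$.

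In case 1 we get $\sum_j\PP(E_j)=\infty$. Suppose that for some $n_0$ the event $\{M_n>e^{\eps n}\text{ for all }n\ge n_0\}$ has probability $\alpha>0$. Let $E_j'$ be the same event for the shifted sequence $(Y_{2^j+i})_{i\ge1}$. It is independent of $E_j$. If $2^j\ge n_0$ and $E'_j$ occurs, then $M_{2^l}>e^{\eps(2^l-2^j)}\ge e^{\eps2^{l-1}}$ for all $l>j$, so $E_l$ does not occur. Hence the events $E_j\cap E'_j$ with $2^j\ge n_0$ are disjoint. This is absurd, since their probabilities $\alpha\PP(E_j)$ have infinite sum.
\end{proof}

We deduce a version of Kaimanovich's strip criterion \cite[Theorem 6.5]{Kai} in which (T) replaces both the entropy and the moment assumptions.

\begin{theo}\label{strip}
Let $\mu$ satisfy \textup{(T)} for a length function $|\cdot|$ on $G$. Let $S:B_-\times B_+\to2^G$ be a measurable equivariant map. Assume that for almost every pair, the set $S=S(\xi_-,\xi_+)$ is nonempty and $\card\{g\in S:|g|\le r\}$ is bounded by a polynomial in $r$. Then $(B_+,\nu_+)$ is the Poisson boundary.
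\end{theo}

\begin{proof}
After translating all strips on the right by a fixed element, we may assume that $\PP(e\in S)>0$. By equivariance, $g_m\in S$ if and only if $e\in S\circ U^m$. By Birkhoff's theorem, the set of such times $m\ge0$ almost surely has a positive density. So it meets $[n/2,n]$ for all large $n$.

Fix $\eps>0$. By Lemma \ref{maxima}, there are infinitely many $n$ with $\max_{i\le n}|s_i|\le e^{\eps n/3}$. For such $n$ large, and $m\in[n/2,n]$, we have $|g_m|\le ne^{\eps n/3}\le e^{\eps m}$. Hence $g_m$ lies in $A_m=\{g\in S:|g|\le e^{\eps m}\}$ for infinitely many $m$. There is $k$, independent of $\eps$, such that the growth of $S$ is $O(r^k)$ for a set of pairs of positive measure. For these pairs, $\card A_m\le e^{(k+1)\eps m}$ for large $m$. Apply Corollary \ref{counting}.
\end{proof}

\subsection{Construction of the strips}

We now work under the assumptions of Theorem \ref{WPD}. Let $\varphi\in\Gamma_\mu$ be WPD, with attracting and repelling points $\varphi^+$ and $\varphi^-$ in $\partial X$. Given disjoint open neighbourhoods $V_\pm\subseteq\partial X$ of $\varphi^\pm$, set
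\[
S(\xi_-,\xi_+)=\{g\in G:\ g^{-1}\xi_-\in V_-\text{ and }g^{-1}\xi_+\in V_+\}.
\]
This is measurable and equivariant. Since $\nu_+$ has no atom at $\varphi^-$, we have $\varphi^j\nu_+(V_+)\to1$, and so $\nu_+(V_+)>0$. Similarly $\nu_-(V_-)>0$, because $\varphi^{-1}\in\Gamma_{\check\mu}$. Thus $\PP(e\in S)>0$. By ergodicity, almost surely the times $n$ with $g_n\in S$ are unbounded in both directions. In particular $S$ is almost surely nonempty.

The next lemma is a variant of the bounded geometry estimates of \cite{MT18,MT21}.

\begin{lemma}\label{height}
One can choose $V_\pm$ and a constant $C$ so that every strip $S=S(\xi_-,\xi_+)$ admits a map $\sigma:S\to\mathbb Z$ which is at most $C$-to-one and satisfies
\[
\bigl|\,|\sigma(g)-\sigma(g')|-d(go,g'o)\,\bigr|\le C\qquad\text{for all }g,g'\in S.
\]
\end{lemma}

\begin{proof}
There is a constant $c$ such that any two distinct points of $\partial X$ are the ends of a \emph{line}, by which we mean a map $\gamma:\mathbb R\to X$ with $|d(\gamma(t),\gamma(t'))-|t-t'||\le c$ \cite[Remark 2.16]{KB}. The distance from a point to a line equals the Gromov product of the ends at that point, up to a uniform error. The product $(\varphi^-|\varphi^+)_{\varphi^mo}$ does not depend on $m$. By hyperbolicity, there is therefore a constant $K$ with the following property: for each $m$, if $V_\pm$ are small enough, then every line from $V_-$ to $V_+$ passes within $K$ of both $o$ and $\varphi^mo$.

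Let $r=6K+3c+1$. Choose $m$ so that the number $M$ of elements moving both $o$ and $\varphi^mo$ by at most $r$ is finite. Then choose $V_\pm$ for this $m$.

Suppose $S\neq\emptyset$, and let $\gamma$ be a line from $\xi_-$ to $\xi_+$. For $g\in S$, pick $t(g)$ and $t'(g)$ such that $\gamma(t(g))$ is within $K$ of $go$ and $\gamma(t'(g))$ is within $K$ of $g\varphi^mo$. Set $\sigma(g)=\lfloor t(g)\rfloor$. The required inequality holds with constant $2K+c+1$.

The number $|t'(g)-t(g)|$ is within $2K+c$ of $d(o,\varphi^mo)$. Suppose that $\sigma(g)=\sigma(h)$, and that $t'-t$ has the same sign at $g$ and $h$. Then $|t'(g)-t'(h)|\le4K+2c+1$. So $d(go,ho)\le r$ and $d(g\varphi^mo,h\varphi^mo)\le r$. This leaves at most $M$ possibilities for $g^{-1}h$, so $\sigma$ is at most $2M$-to-one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{WPD} under condition \textup{(T)}]
By Lemma \ref{height}, $\card\{g\in S:|g|\le r\}$ grows at most linearly in $r$. Apply Theorem \ref{strip}.
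\end{proof}

\subsection{The finite entropy case}

The following argument is a version of the pin-down method of \cite{CFFT}, with visits to the strip in place of pivotal times.

\begin{proof}[Proof of Theorem \ref{WPD} when $\mu$ has finite entropy]
Call $n\in\mathbb Z$ \emph{good} if $g_n\in S$. Consecutive good times $a<b$ bound a \emph{gap} $(a,b]$, and the gaps partition $\mathbb Z$. Let $(F_L)$ be an increasing sequence of finite sets exhausting $G$. Call a gap \emph{exceptional} if its length exceeds $L$, or if one of its increments lies outside $F_L$. Set $Z_i=(s_i,\mathbf 1_{i\text{ is good}})$ if $i$ lies in an exceptional gap, and $Z_i=\ast$ otherwise. The process $(Z_i)$ is stationary and ergodic. Let $\kappa$ be the law of $Z_1$.

As $L\to\infty$ we have $\kappa(\ast)\to1$, while always $\kappa(g,0),\kappa(g,1)\le\mu(g)$. By dominated convergence, the entropy of $\kappa$ tends to $0$. Fix $\eps>0$, and choose $L$ so that this entropy and $1-\kappa(\ast)$ are both less than $\eps$. By Birkhoff's theorem, almost surely for all large $n$ the word $Z_1\cdots Z_n$ satisfies $\prod_i\kappa(Z_i)\ge e^{-\eps n}$ and has at most $\eps n$ letters other than $\ast$. At most $e^{\eps n}$ words have these properties.

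Fix a pair $(\xi_-,\xi_+)$ with $e\in S$, so that $0$ is good, and let $n$ be a large good time. Then $(0,n]$ is a union of gaps. The word $Z_1\cdots Z_n$ determines the exceptional ones, and the element $g_a^{-1}g_b$ for each of them. Across an exceptional gap, $\sigma(g_b)-\sigma(g_a)$ is within $C$ of $\pm|g_a^{-1}g_b|$. Across any other gap, it is at most $(b-a)\max_{F_L}|\cdot|+C$ in absolute value. So the word, together with a choice of at most $\eps n$ signs, determines $\sigma(g_n)-\sigma(e)$ up to an error $O(n)$. It follows that $g_n$ lies in a set $A_n$, depending only on the pair, of cardinality $e^{\eps n}2^{\eps n}O(n)$. This is at most $e^{2\eps n}$ for large $n$, and Corollary \ref{counting} applies.
\end{proof}

\section{Optimality of the tail condition}

This section proves Theorem \ref{C}. We fix $\theta$ and $\eps>0$ for which the series in (T) converges. In particular $\theta$ is everywhere positive.

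\subsection{Definition of the measure}

\begin{lemma}\label{free}
The group $\Out$ has a finite generating set $t_0,\dots,t_{q-1}$, with $q\ge2$, which freely generates a free monoid.
\end{lemma}

\begin{proof}
Take fully irreducible elements $\Phi,\Psi$ with four distinct fixed trees. Let $D_\Phi,D_\Psi\subseteq\CVb$ be disjoint compact neighbourhoods of their attracting trees that miss both repelling trees, and let $D=D_\Phi\cup D_\Psi$. After passing to powers, $\Phi D\subseteq D_\Phi$ and $\Psi D\subseteq D_\Psi$. The sets $\Psi^j\Phi D$, for $j\ge0$, are then disjoint subsets of $D$.

Let $h_1,\dots,h_k$ generate $\Out$. For each $i$, choose $\Theta\in\{\Phi,\Psi\}$ whose repelling tree is not the image under $h_i$ of the attracting tree of $\Phi$. For $m,n$ large, $h_i'=\Theta^mh_i\Phi^n$ maps $D$ into $D$. The elements $\Phi$, $\Psi\Phi$ and $\Psi^{i+1}\Phi h'_i$, for $1\le i\le k$, generate $\Out$ and map $D$ to disjoint subsets of $D$. By ping-pong they generate a free monoid.
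\end{proof}

Let $\zeta=(\zeta_1,\zeta_2,\dots)$ be independent uniform digits in $\{0,\dots,q-1\}$. For integers $x,\ell\ge0$, set
\[
u_\ell(x)=\sum_{j=1}^\ell\zeta_{x+j}\,q^{j-1}\in\{0,\dots,q^\ell-1\},\qquad f_\ell(x)=x+\ell+u_\ell(x)+1 .
\]
So a step of \emph{type} $\ell$ reads $\ell$ digits as an integer $u$, and then advances by $u+1$ further digits. Let $(\ell_n)_{n\ge1}$ be independent types with a law $p$ chosen below, independent of $\zeta$. Define
\[
X_0=0,\qquad X_n=f_{\ell_n}(X_{n-1}),\qquad g_n=t_{\zeta_1}\cdots t_{\zeta_{X_n}} .
\]
Given the types, the $X_n$ are stopping times for $\zeta$. So $(g_n)$ is a random walk, and we let $\mu$ be the law of $g_1$. If $p(0)>0$, the support of $\mu$ contains every $t_i$, and hence generates $\Out$. Let $C\ge1$ bound the lengths $|t_i|$. Then $|g_1|\le Y_1$, where $Y_n=2Cq^{\ell_n}$.

To define $p$, let $\tau(k)=\min\{\theta(2Cq^k),k^{-1/2}\}$ and let $k_0\ge2$. Put $p(k)=\tau(k)-\tau(k+1)$ for $k\ge k_0$, and $p(0)=1-\tau(k_0)$. This law has infinite support. For large $r$ we have $\PP(Y_1>r)=\tau(k)$, where $k$ is the least integer with $2Cq^k>r$. Hence
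\[
\min\{\theta(qr),(2\log r)^{-1/2}\}\le\PP(Y_1>r)\le\theta(r).
\]
The upper bound is the tail estimate required in Theorem \ref{C}. The lower bound gives
\[
\PP(Y_1>e^{\eps n/2})\ge\min\{\theta(e^{\eps n}),(\eps n)^{-1/2}\}
\]
for large $n$. So the series in (T) for the tail of $Y_1$ converges at $\eps/2$. Let $c=\eps/9$. By Lemma \ref{maxima}, almost surely $\max_{i\le n}q^{\ell_i}\ge e^{cn}$ for all large $n$, whatever the value of $k_0$.

The law $p$ has a finite logarithmic moment on $\mathbb N$, and hence finite entropy. Its weights $p(k)$ for $k\ge k_0$ do not depend on $k_0$, so its entropy tends to $0$ as $k_0\to\infty$. We fix $k_0$ so that the entropy of $p$ is less than $c/8$.

For $K\ge1$, call a sequence of types \emph{typical} if, for all $n\ge1$,
\begin{equation}\label{typical}
p(\ell_1)\cdots p(\ell_n)\ge\frac{e^{-cn/8}}K,\qquad\ell_n\le Kn^3,\qquad\max_{i\le n}q^{\ell_i}\ge\frac{e^{cn}}K .
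\end{equation}
Almost every sequence is typical for some $K$. Indeed, the first condition follows from the law of large numbers, the second from the Borel--Cantelli lemma, and the third from the above. We fix $K$ so that typical sequences have positive probability. By the first condition, they have at most $Ke^{cn/8}$ distinct prefixes of length $n$.

\subsection{Disjoint itineraries along the same word}

Let $k$ be a large integer with $p(k)>0$. An \emph{itinerary from $y$} is a sequence given by $y_0=y$ and $y_{n+1}=f_{\ell_n}(y_n)$, where $\ell_0=k$ and $(\ell_n)_{n\ge1}$ is typical. Its \emph{windows} are the integer intervals $W_n=[y_n,y_n+\ell_n]$. They are pairwise disjoint, and the value $u_n=u_{\ell_n}(y_n)$ is read inside $W_n$.

\begin{prop}\label{disjoint}
If $k$ is large enough, then for a set of $\zeta$ of probability at least $1/2$, no window of an itinerary from $0$ meets a window of an itinerary from $k+1$.
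\end{prop}

\begin{proof}
We use primes for itineraries from $k+1$. If two itineraries have windows that meet, choose $W_i\cap W'_j\ne\emptyset$ with $i+j$ minimal. Then
\begin{equation}\label{contact}
W_i\cap W'_j\neq\emptyset,\quad\text{and }W_0,\dots,W_{i-1},W'_0,\dots,W'_{j-1}\text{ are pairwise disjoint.}
\end{equation}
Also $m=\max\{i,j\}\ge1$, since $W_0=[0,k]$ and $W'_0=[k+1,2k+1]$.

Fix $i$, $j$ and the prefixes $(\ell_1,\dots,\ell_i)$ and $(\ell'_1,\dots,\ell'_j)$. We bound the probability of \eqref{contact}. A list of values $(u_0,\dots,u_{i-1},u'_0,\dots,u'_{j-1})$ determines all the windows in \eqref{contact}. If these satisfy \eqref{contact}, then the list prescribes the digits of $\zeta$ on disjoint sets. So it occurs with probability exactly $\prod_{r<i}q^{-\ell_r}\prod_{r<j}q^{-\ell'_r}$. Therefore the probability of \eqref{contact} is at most the probability that $W_i$ meets $W'_j$ when the $u_r$ and $u'_r$ are \emph{independent} and uniform in their ranges.

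The difference $y_i-y'_j$ is a constant plus $\sum_{r<i}u_r-\sum_{r<j}u'_r$. The windows meet only if it takes one of $\ell_i+\ell'_j+1$ values. Condition on all the variables except one with the largest range, of size $Q$ say. The probability is then at most $(\ell_i+\ell'_j+1)/Q$. We have $Q\ge q^k$, and $Q\ge e^{c(m-1)}/K$ by \eqref{typical}. So the probability of \eqref{contact} is at most
\[
(2k+2Km^3+1)\,q^{-k/2}K^{1/2}e^{-c(m-1)/2}.
\]
For each $m$ there are $2m+1$ pairs $(i,j)$, and for each of these at most $K^2e^{cm/4}$ pairs of prefixes. The total probability is thus at most
\[
K^{5/2}e^{c/2}\,q^{-k/2}\sum_{m\ge1}(2m+1)(2k+2Km^3+1)\,e^{-cm/4},
\]
which tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{An invariant event that the limit tree does not determine}

\begin{proof}[Proof of Theorem \ref{C}]
Fix $k$ as in Proposition \ref{disjoint}. Let $J(\zeta)\subseteq\mathbb N$ be the set of all points of all itineraries from $0$. It depends measurably on $\zeta$, since there are only countably many finite prefixes of typical sequences. As the $t_i$ generate a free monoid, $g_n$ determines $X_n$ and the first $X_n$ digits of $\zeta$. So any tail of the sample path determines $\zeta$, and
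\[
E=\{X_n\in J(\zeta)\text{ for all large }n\}
\]
is an event of the sample path which is invariant under the time shift.

Let $\zeta$ satisfy the conclusion of Proposition \ref{disjoint}. If the types are $k$ followed by a typical sequence, then $(X_n)$ is an itinerary from $0$, and $E$ occurs. Suppose instead that they consist of $k+1$ zeros, then $k$, then a typical sequence. Since $f_0(x)=x+1$, the sequence $(X_n)_{n\ge k+1}$ is an itinerary from $k+1$. It avoids $J(\zeta)$, so $E$ does not occur. Both cases have positive probability, and the types are independent of $\zeta$. Hence $0<\PP(E\mid\zeta)<1$ with probability at least $1/2$, so $E$ is not determined by $\zeta$.

On the other hand, $(g_n)$ is a subsequence of the random walk $(t_{\zeta_1}\cdots t_{\zeta_x})_{x\ge0}$, which is nonelementary. By Theorem \ref{A} applied to that walk, $T_\infty$ is almost surely a function of $\zeta$. So $T_\infty$ does not determine $E$, and $(\partial CV_N,\nu)$ is not the Poisson boundary.
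\end{proof}

\begin{rk}
Taking for $t_0,t_1$ a basis of $F_2$, the same proof shows that (T) is also the exact threshold for the free group and its Gromov boundary. In both settings, the support of our measure generates the ambient group as a group but not as a semigroup. We do not claim that the examples can be made symmetric with the same tails.
\end{rk}

\end{document}
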